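\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\OLP}{OPT_{LP}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{Multiple Traveling Salesmen in Asymmetric Metrics:\\ Rounding Arbitrary Flows with No Extra Salesmen}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the $k$-Person Asymmetric Traveling Salesmen Path problem ($k$-ATSPP), all nodes of an asymmetric metric must be covered by $k$ paths from $s$ to $t$. Friggstad rounded the Held-Karp relaxation of this problem to at most $k+\frac kb$ paths costing $O(b\log n)$ times its value, and Christalla and Traub removed the logarithm. With exactly $k$ paths, their guarantee is $O(k)$.

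We dispense both with the extra paths and with the assumption that the flow being rounded satisfies the cut constraints. Every $s$-$t$ flow $x$ of value $k$ can be rounded to exactly $k$ random paths whose expected cost is $O(1)$ times that of $x$ and which miss each node $v$ with probability $O(1-\lambda_v)$. Here $\lambda_v$ is the connectivity from $s$ to $v$ in $x$, capped at $1$, and the constants depend on neither $n$ nor $k$. This follows from a deterministic, LP-relative, constant-factor approximation for the prize-collecting version of $k$-ATSPP. If all cut constraints hold, the flow may even have value $k+1-\epsilon$, at a loss of $\Theta(1/\epsilon)$.
\end{abstract}

\section{Introduction}

An \emph{asymmetric metric} is a complete directed graph on a set $V$ of $n$ nodes with costs $d_{uv}\ge 0$ obeying $d_{uv}\le d_{uw}+d_{wv}$. Fix distinct $s,t\in V$ and an integer $k\geq 1$, and put $N=V-\{s,t\}$. In $k$-ATSPP we look for $k$ paths from $s$ to $t$ that together visit all of $N$ and have the least total cost. In \emph{Prize-Collecting $k$-ATSPP} a node $v\in N$ may be left unvisited at a penalty $\pi_v\ge0$, and we minimize the cost of the $k$ paths plus the penalties paid. Large penalties give back $k$-ATSPP.

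For tours, penalties add little difficulty. One drops the nodes that the LP visits to an extent below some threshold and scales up the LP solution \cite{BGSW}. With $k$ paths this fails, because scaling also multiplies the number of salesmen. Suppose $N$ has $k+1$ nodes, each with penalty $1$, at distance $0$ from $s$ and to $t$ but very far from each other. The LP can send $\frac{k}{k+1}$ units through each node and pay $1$ in total. A threshold then drops all the nodes or none, and both choices are bad. So the nodes to visit must be chosen together with the paths.

\subsection{Related Work}

Friggstad, Salavatipour and Svitkina \cite{FSS} gave an $O(k^2\log n)$-approximation for $k$-ATSPP. Our starting point is the main theorem of Friggstad \cite{Fr}: for every integer $b\ge1$ one can find between $k$ and $k+\frac kb$ paths whose cost is $O(b\log n)$ times the value of a Held-Karp type relaxation. He asked whether the resulting ratio $O(k\log n)$ for exactly $k$ paths can have a milder dependence on $k$.

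Since then, constant integrality gaps were proved for tours by Svensson, Tarnawski and V\'egh \cite{STV} and for a single path by K\"ohne, Traub and Vygen \cite{KTV}. Hajiaghayi and Yun \cite{HY} obtain a ratio of about $12.26$ for both. Friggstad and Swamy \cite{FS} showed that, for one path, it is enough for every cut to carry a constant $\rho>1/2$ units of flow.

The closest work is by Christalla and Traub \cite{CT}. They find $(1+\epsilon)k$ paths of cost $O(1/\epsilon)$ times the LP value, and hence an $O(k)$-approximation with exactly $k$ paths. When $k$ is fixed, Li \cite{Li} reduces the problem to the tour version with an arbitrarily small loss. Zhao and Xiao \cite{ZX} give constant-factor approximations for a single salesman who must collect a quota of prizes. We know of no published ratio independent of $k$ when $k$ is part of the input, with or without penalties.

\subsection{Our Results}

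A \emph{$\kappa$-flow} is a nonnegative $s$-$t$ flow of value $\kappa$ that uses no arc entering $s$ or leaving $t$. It may contain cycles. We write $d(x)$ for the cost of $x$ and $x^-(B)$ for the flow entering a set $B$. The \emph{connectivity} of $v\in N$ is
\[ \lambda_x(v)=\min\{x^-(B): v\in B\subseteq N\}. \]
Let $\OLP$ be the value of the following relaxation.
\begin{align}
\text{minimize: }\quad & d(x)+\sum_{v\in N}\pi_vz_v \label{lp}\\
\text{subject to: }\quad & x^-(B)+z_v\ge1 \qquad \forall\, v\in B\subseteq N \notag\\
& x \text{ is a $k$-flow},\quad z\ge0. \notag
\end{align}

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm for Prize-Collecting $k$-ATSPP that finds exactly $k$ paths whose cost plus penalty is at most $C\cdot\OLP$.
\end{theorem}

By duality this is a statement about all flows.

\begin{theorem}\label{thm:flow}
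For every $k$-flow $x$ there is a distribution over collections of exactly $k$ paths from $s$ to $t$, of expected cost at most $C\cdot d(x)$, that misses each $v\in N$ with probability at most $C\cdot\max\{0,1-\lambda_x(v)\}$.
\end{theorem}

When every node must be visited, the LP can be given almost one more salesman than the algorithm. Let $LP(\kappa)$ be the least cost of a $\kappa$-flow in which every node of $N$ has connectivity at least $1$.

\begin{theorem}\label{thm:kappa}
For $k\le\kappa<k+1$ we can efficiently find exactly $k$ paths that visit all nodes and cost at most $\frac{C}{k+1-\kappa}\cdot LP(\kappa)$. For all such $k$ and $\kappa$, this is best possible up to the factor $C$.
\end{theorem}

The relaxation in \cite{Fr} has value at least $LP(k)$. So the case $\kappa=k$ replaces the $k+\frac kb$ paths of \cite{Fr,CT} by $k$ paths, and their ratios $O(b\log n)$ and $O(b)$ by $O(1)$. The constant $C$ produced by our proof is enormous. It is not competitive with \cite{CT,HY,Li} for small $k$.

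Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:flows} derives the other two theorems and a result on outliers. Section~\ref{sec:future} states what we could not prove.

\section{A Constant-Factor Approximation for Prize-Collecting $k$-ATSPP}\label{sec:main}

The plan is to replace the LP solution by a $k$-flow whose positive values are all at least an absolute constant, and in which every node has connectivity at least $1$ unless we pay its penalty. Such a flow is easy to round.

\subsection{Preliminaries}

All data are rational, $k$ is written in unary, and $O(\cdot)$ hides only absolute constants. We identify a collection of paths with the flow it defines. A flow is \emph{on $W\subseteq N$} if it uses only nodes of $W\cup\{s,t\}$. We write $x(B,B')$ for the flow on arcs from $B$ to $B'$, and $x[B]$ for the restriction of $x$ to arcs inside $B$. For $B\subseteq N$, the flow leaving $B$ also equals $x^-(B)$.

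\emph{Components} of a flow are the weak components of its support, including isolated nodes. Given an integral $k$-flow $F$, we can find $k$ paths from $s$ to $t$, of cost at most $d(F)$, whose interiors partition the nodes of $N$ in the component of $s$. To do so, decompose $F$ into paths and cycles, splice in one copy of each cycle of that component, and shortcut. We call this \emph{extracting paths} from $F$.

We use three known results. The first follows from the splitting-off theorem for Eulerian digraphs, applied after adding $k$ units on the arc $ts$ and clearing denominators.

\begin{theorem}[Frank \cite{Frank}, Jackson \cite{Jackson}]\label{thm:split}
For every $k$-flow $x$ and $W\subseteq N$ there is a $k$-flow $x'$ on $W$ with $d(x')\le d(x)$ and $\lambda_{x'}(v)\ge\lambda_x(v)$ for all $v\in W$.
\end{theorem}

\begin{theorem}[Friggstad and Swamy \cite{FS}]\label{thm:fs}
Let $\frac12<\rho\le1$. Given a $1$-flow $x$ with $\lambda_x(v)\ge\rho$ for all $v\in N$, we can efficiently find a Hamiltonian $s$-$t$ path of cost $O(d(x)/(2\rho-1))$.
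\end{theorem}

\begin{theorem}[Christalla and Traub \cite{CT}]\label{thm:ct}
Let $D$ be a digraph with nonnegative arc costs $c$ and a set of depots. Let $f$ have minimum cost among circulations with $f^-(B)\ge1$ for every nonempty set $B$ of non-depots. We can efficiently find an integral circulation $g$ satisfying the same constraints, with $c(g)\le15\,c(f)$ and $\lfloor f^-(v)\rfloor\le g^-(v)\le\lceil f^-(v)\rceil$ at every depot $v$.
\end{theorem}

Fix
\[ \eta=\frac1{2000}\qquad\text{and}\qquad M=\frac3\eta+1 . \]
Solve LP~\eqref{lp} and delete all nodes with $z_v>\eta$. Their penalties sum to at most $\OLP/\eta$. Solve the LP again on the remaining nodes with the extra constraints $z_v\le\eta$. By Theorem~\ref{thm:split} its value is at most $\OLP$. For the rest of this section, $N$ is the set of remaining nodes and $(x,z)$ is this second solution. In particular, $x^-(B)\ge1-\eta$ for all nonempty $B\subseteq N$.

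\subsection{The Algorithm}

The algorithm has three subroutines. The first confines the sets that have no spare flow to individual paths of a cheap path system.

\begin{lemma}\label{lem:paths}
We can efficiently find a $k$-flow $\bar x\ge x$ and a partition $\cQ$ of $N$ into paths such that $d(\bar x)+d(\cQ)=O(d(x))$, and $\bar x^-(B)\ge1+\eta$ for every $B\subseteq N$ that meets two paths of $\cQ$.
\end{lemma}

The second rounds a flow while protecting the subsets of each path in a given system. Nodes in $L$ are those whose penalty we pay.

\begin{lemma}\label{lem:round}
Let $A\subseteq W\subseteq N$ and let $\cP$ be a partition of either $W-A$ or $W$ into paths. Suppose a $k$-flow $X$ has $\lambda_X(v)\ge1-z_v$ on $W$ and $\lambda_X(v)\ge1+\eta$ on $A$. Put $\Lambda=2d(X)+2d(\cP)+\sum_v\pi_vz_v$.

We can efficiently find a $k$-flow $F$ on $W$ and a set $L\subseteq W-A$ with $d(F)+\pi(L)\le14\Lambda/\eta$, such that $F^-(B)\ge1$ whenever $B$ lies within one path of $\cP$ and $B\not\subseteq L$. Moreover:
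\begin{enumerate}
\item[(a)] If $\cP$ partitions $W-A$, then $F$ is integral and $F^-(B)\ge1$ for every nonempty $B\subseteq A$.
\item[(b)] If $\cP$ partitions $W$, then $F/\eta$ is integral and $F^-(B)\ge1+\eta$ whenever $B$ lies within one path of $\cP$ and meets $A$.
\end{enumerate}
\end{lemma}

The third rounds any flow whose support is cheap. It is proved in Appendix~\ref{app:sparse}.

\begin{lemma}\label{lem:sparse}
Let $Y$ be a $k$-flow with support $E$, and suppose $\lambda_Y(v)\ge1$ for all $v$ in a set $R\subseteq N$. We can efficiently find $k$ paths from $s$ to $t$ that visit all of $R$ and cost at most $d(Y)+3\sum_{uv\in E}d_{uv}$.
\end{lemma}

Algorithm~\ref{alg} first computes $M$ integral $k$-flows and sets aside their cycles, in the tradition of \cite{FGM,FSS,Fr}. The cycles accumulate in a circulation $Z$. A node is \emph{active} if it is incident to an arc of $Z$, and a \emph{cluster} is a component of $Z$ formed by active nodes. We will see that each cluster is missed by the paths of at most one iteration. The average of these paths therefore falls short by at most $1/M$ on a cluster. On the other hand, the LP can send $1+\eta$ units to every cluster. The second loop uses this surplus to cancel the shortfall completely.

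\begin{algorithm}[ht]
\caption{Rounding $(x,z)$ to exactly $k$ paths.}\label{alg}
\begin{algorithmic}[1]
\State Find $\bar x$ and $\cQ$ by Lemma~\ref{lem:paths} \label{step:Q}
\State $W\gets N$, \ $Z\gets0$ \Comment{$A$ always denotes the current set of active nodes}
\For{$i=1,\dots,M$}
\State Shortcut $\cQ$ to $W-A$ and apply Lemma~\ref{lem:round}(a) to get $F_i$ and $L_i$
\State Extract paths $H_i$ from $F_i$ and let $V_i\subseteq N$ be the set of their interior nodes
\For{each component $K\subseteq W-V_i$ of $F_i$}
\State \textbf{if} $K$ meets $A$ or two paths of $\cQ$ \textbf{then} $Z\gets Z+F_i[K]$ \textbf{else} $W\gets W-K$
\EndFor
\EndFor
\For{$i=1,\dots,M$}
\State Apply Lemma~\ref{lem:round}(b) to $A\cap V_i\subseteq V_i$ and the interiors of $H_i$ to get $F'_i$ and $L'_i$
\EndFor
\State $Y\gets Z+\frac1M\sum_{i=1}^M\left(\frac23H_i+\frac13F'_i\right)$, \ $R\gets W-\bigcup_iL'_i$
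\State Return the paths given by Lemma~\ref{lem:sparse} for $Y$ and $R$
\end{algorithmic}
\end{algorithm}

We first analyze the algorithm taking the three lemmas for granted.

\begin{lemma}\label{lem:inv}
Every call to Lemma~\ref{lem:round} is valid with $X=\bar x+Z$. Every node deleted from $W$ in iteration $i$ belongs to $L_i$ and is never active.
\end{lemma}
\begin{proof}
A component added to $Z$ meets two paths of $\cQ$ or meets an existing cluster. So every cluster meets two paths of $\cQ$. Let $B\subseteq N$ contain an active node. Either $Z$ enters $B$, and then $X^-(B)\ge2-\eta$, or $B$ contains a whole cluster, and then $\bar x^-(B)\ge1+\eta$. The remaining connectivity bounds hold because $X\ge x$.

A deleted component $K$ has no active node, lies within one path of $\cQ$, and has $F_i^-(K)=0$. Hence $K\subseteq L_i$. Later flows $F_j$ avoid $K$, so its nodes do not become active.
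\end{proof}

\begin{lemma}\label{lem:once}
Every final cluster meets $V_i$ for all but at most one index $i$.
\end{lemma}
\begin{proof}
Let $K$ be a final cluster with $K\cap V_i=\emptyset$. In iteration $i$, each node of $W-V_i$ is deleted or ends up active. No node of $K$ is ever deleted, so $K\subseteq A$ from then on. For $j>i$, Lemma~\ref{lem:round}(a) gives an arc of $F_j$ entering $K$. If this arc were outside the component of $s$, it would be added to $Z$, and $K$ would not be a final cluster. So $K$ meets $V_j$ for every $j>i$.
\end{proof}

\begin{lemma}\label{lem:conn}
$Y$ is a $k$-flow, and $\lambda_Y(v)\ge1$ for every $v\in R$.
\end{lemma}
\begin{proof}
$Y$ is a convex combination of $k$-flows plus a circulation on $N$, so it is a $k$-flow. Let $v\in R$ and $v\in B\subseteq N$. Since $Z$ is integral, we may assume $Z^-(B)=0$. Put $Y_i=\frac23H_i+\frac13F_i'$.

Consider an index $i$ with $B\cap V_i\neq\emptyset$. If $B$ meets two paths of $H_i$, then $Y_i^-(B)\ge\frac43$. Otherwise $B\cap V_i$ lies within one path of $H_i$. As $F'_i$ is a flow on $V_i$, we then have
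\[ Y_i^-(B)\ge\tfrac23+\tfrac13(F'_i)^-(B\cap V_i). \]
By Lemma~\ref{lem:round}, in both cases $Y_i^-(B)\ge1$ if $B\cap V_i\not\subseteq L_i'$, and $Y_i^-(B)\ge1+\eta/3$ if $B\cap V_i$ has an active node.

If $v$ is inactive, then $v\in V_i-L_i'$ for every $i$, and so $Y^-(B)\ge1$. If $v$ is active, then $B$ contains its cluster, and Lemma~\ref{lem:once} gives
\[ Y^-(B)\ge\Big(1-\frac1M\Big)\Big(1+\frac\eta3\Big)=1.\qedhere \]
\end{proof}

\subsection{Finding the Paths $\cQ$ in Step \ref{step:Q}}

For nonempty $B\subseteq N$ let $e(B)=x^-(B)-(1-\eta)\ge0$. Call $B$ \emph{narrow} if $x^-(B)<1+\eta$, that is, if $e(B)<2\eta$. Call it \emph{thin} if $e(B)\le0.15$.

On subsets of $N$, the function $x^-$ is half the cut function of the undirected graph obtained from $x$ by identifying $s$ and $t$. Narrow sets are near-minimum cuts of this graph, so they can be listed in polynomial time \cite{NNI}. Submodularity and posimodularity of the cut function give
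\begin{align}
e(B\cup B')&\le e(B)+e(B') &&\text{if } B\cap B'\ne\emptyset,\label{eq:union}\\
e(B-B')&\le e(B)+e(B') &&\text{if } B-B'\neq\emptyset\text{ and } B'-B\ne\emptyset.\label{eq:diff}
\end{align}
The next claim is an uncrossing argument in the spirit of the structure theory of near-minimum cuts \cite{Benczur}.

\begin{claim}\label{cl:parts}
We can efficiently partition the union of the narrow sets into \emph{parts} $P$ with $e(P)\le6\eta$ so that each narrow set meets at most five parts.
\end{claim}
\begin{proof}
We first rule out one configuration. Suppose $S,D_1,D_2,D_3\subseteq N$ are nonempty, the $D_i$ are disjoint and lie all inside $S$ or all outside $S$, and $e(S\triangle D_i)\le6\eta$ for each $i$. The arcs that enter or leave $S$ and have an end in $D_i$ carry
\[ x^-(S)+x^-(D_i)-x^-(S\triangle D_i)\ \ge\ x^-(S)-6\eta \]
units. These three arc sets are disjoint and carry at most $2x^-(S)$ in total. So $x^-(S)\le18\eta$, which is impossible.

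Let $\mathcal U$ be an inclusion-minimal family of maximal narrow sets that covers the union of the narrow sets. For each member, fix a \emph{private} node that lies in no other member. Let $B$ be any maximal narrow set.

Suppose $U_1,U_2,U_3\in\mathcal U$ meet $B$ and have their private nodes outside $B$. Let $S=B\cup U_1\cup U_2\cup U_3$, and let $S_i$ be the same union with $U_i$ left out. Then $e(S_i)\le6\eta$ by \eqref{eq:union}, and the sets $D_i=S-S_i$ form the forbidden configuration.

Suppose $B$ contains the private nodes of $U_1,\dots,U_4\in\mathcal U$. None of these equals $B$, so by maximality each has a node outside $B$. The set $S=B-(U_1\cup U_2\cup U_3)$ contains the private node of $U_4$. For $i\le 3$, let $S_i$ be the same difference with $U_i$ left out. Then $e(S_i)\le6\eta$ by \eqref{eq:diff}, and the sets $D_i=S_i-S$ form the forbidden configuration.

So every narrow set meets at most $2+3$ members, and every member meets at most two others. Order $\mathcal U$ and subtract from each member all earlier ones. By \eqref{eq:diff}, the resulting parts have $e(P)\le6\eta$.
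\end{proof}

\begin{claim}\label{cl:link}
\begin{enumerate}
\item[(i)] For thin $K$ we can efficiently find a Hamiltonian path of $K$ of cost $O(d(x[K]))$.
\item[(ii)] Let $K,K'\subseteq N$ be disjoint with $\gamma:=x(K,K')-e(K)-e(K')>0$. Then $d_{uv}\le d(x[K\cup K'])/\gamma$ for all $u\in K$ and $v\in K'$.
\end{enumerate}
\end{claim}
\begin{proof}
(i) Add a new source and sink to $K$. Arcs leaving the source or entering the sink cost $0$, and the other new arcs cost $\max_{u,v} d_{uv}$. Let the flow entering $K$ come from the source and the flow leaving $K$ go to the sink. Divide by $x^-(K)$ and apply Theorem~\ref{thm:fs} with $\rho=0.8$.

(ii) Let $u\in S\subseteq K$ and $v\in S'\subseteq K'$. At least $1-\eta$ units leave $S$, and at most $x^-(K)-x(K-S,K')$ of them leave $K$. Hence $x(S,K-S)\ge x(K-S,K')-e(K)$. Symmetrically, $x(K'-S',S')\ge x(K,K'-S')-e(K')$. Therefore
\[ x(S,K-S)+x(S,S')+x(K'-S',S')\ge\gamma . \]
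So every $u$-$v$ cut in $x[K\cup K']$ has capacity at least $\gamma$. Thus $x[K\cup K']$ contains a $u$-$v$ flow of value $\gamma$, which costs at least $\gamma d_{uv}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Form a digraph $\Gamma$ on the parts, with an arc $PP'$ if $x(P,P')\ge13\eta$. Call a cycle of $\Gamma$ \emph{short} if it has at most five parts. For each short cycle, join the Hamiltonian paths of its parts into a cycle, and let $Z_0$ be the sum of these cycles. Claim~\ref{cl:link}(ii) applies to each joining arc with $\gamma\ge\eta$. Degrees in $\Gamma$ are $O(1/\eta)$, so each part is on $O(1)$ short cycles, and $d(Z_0)=O(d(x))$. Let $\bar x=x+Z_0$.

Merge parts that share a short cycle, transitively, and call the resulting node sets \emph{blocks}. Draw a \emph{heavy} arc $KK'$ between thin blocks if $x(K,K')\ge3/4$. A thin block has $x^-(K)<3/2$, so the heavy arcs form disjoint paths and cycles. Delete one arc from each cycle. Then join the Hamiltonian paths of the thin blocks along the remaining heavy arcs. This costs $O(d(x))$ by Claim~\ref{cl:link}, now with $\gamma\ge0.45$. Let $\cQ$ consist of these paths and a one-node path for every other node.

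It remains to show that a narrow set $B$ with $Z_0^-(B)=0$ lies within one path of $\cQ$. Let $\hat B\supseteq B$ be the union of the at most five parts that meet $B$. By \eqref{eq:union}, $e(\hat B)\le32\eta$. A block with several parts is a component of $Z_0$, so it is contained in $B$ or disjoint from it. Hence $\hat B$ is a union of blocks.

Every cycle of $\Gamma$ within $\hat B$ is short. So these blocks are the strong components of $\Gamma$ restricted to $\hat B$. List them in topological order as $K_1,\dots,K_m$. There are at most ten pairs of parts, so the total flow $\beta$ from later to earlier blocks is at most $130\eta$.

Let $I=K_i\cup\dots\cup K_j$. At most $x^-(\hat B)+\beta$ units leave $K_i\cup\dots\cup K_m$, so at most that many enter it. Thus $x^-(I)\le x^-(\hat B)+2\beta$, which gives $e(I)\le292\eta<0.15$. In particular, every $K_i$ is thin. Furthermore,
\[ x(K_i,K_{i+1})\ge x^-(K_i)+x^-(K_{i+1})-x^-(K_i\cup K_{i+1})-\beta\ge1-423\eta>\tfrac34 . \]
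So $K_1,\dots,K_m$ lie in one component of the heavy arcs, and hence on one path of $\cQ$.
\end{proof}

\subsection{Finding the Flows $F_i$ and $F_i'$}

We encode the constraints on subsets of the paths in $\cP$ by a network $D$ with arc costs $c$. A node $v$ on a path of $\cP$ has four copies $v^0,v^1,v^2,v^3$. Every other node $v$ of $W\cup\{s,t\}$ has a single copy, called both $v^1$ and $v^3$. The arcs are as follows.
\begin{itemize}
\item For distinct $u,v$ on the same path, $u^1v^1$ and $u^3v^3$, each of cost $d_{uv}$. If $uv$ is an arc of that path, also $u^2v^2$ of cost $d_{uv}$.
\item For all other distinct $u\ne t$ and $v\ne s$, an \emph{outer} arc $u^3v^1$ of cost $d_{uv}$.
\item For $v$ on a path, $v^1v^2$ and $v^2v^3$ of cost $0$. If $v\notin A$, also a \emph{penalty cycle} consisting of $v^2v^0$ of cost $\pi_v$ and $v^0v^2$ of cost $0$.
\item The arc $ts$, of cost $0$.
\end{itemize}
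Flow that arrives at a path moves freely in layer $1$, moves forward along the path in layer $2$, and moves freely in layer $3$ before it leaves.

Let $g$ be a circulation in $D$ with $g_{ts}=k$. Identifying copies and dropping $ts$ \emph{projects} $g$ to a $k$-flow $F$ on $W$, and $c(g)=d(F)+\sum_v\pi_vg_{v^2v^0}$. If $B$ lies within one path and $v\in B$, then
\begin{equation}\label{eq:proj}
F^-(B)\ge g^-(v^2)-g_{v^2v^0}.
\end{equation}
To see this, decompose $g$ into simple cycles. Every cycle through $v^2$, other than the penalty cycle, uses an outer arc into the path of $v$. Its projection therefore enters $B$.

Conversely, a flow can be lifted to $D$ with no loss of connectivity. The proof is in Appendix~\ref{app:lift}.

\begin{lemma}\label{lem:lift}
Let $X$ be a $k$-flow on $W$ and let $0\le r_v\le\min\{2,\lambda_X(v)\}$ for each $v$ on a path of $\cP$. There is a circulation $f$ in $D$ with $f_{ts}=k$ that agrees with $X$ on outer arcs, avoids the penalty cycles, has $f^-(v^2)\ge r_v$ for all such $v$, and costs at most $2d(X)+2d(\cP)$.
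\end{lemma}

In part (a) below, the passage to reduced costs follows \cite{CT}. So does the idea of bounding dual variables by comparison with a second LP solution. There the comparison is between two numbers of salesmen, while here it uses the surplus on $A$.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
By Theorem~\ref{thm:split} we may assume that $X$ is a flow on $W$. Lift it with $r_v=1+\eta$ for $v\in A$ and $r_v=1-z_v$ otherwise, and add $z_v$ units on the penalty cycle of each $v\in W-A$. Call the result $f$. Then $c(f)\le\Lambda$. In each case we compute a circulation $g$, let $F$ be its projection, and let $L$ be the set of nodes whose penalty cycle $g$ uses.

\smallskip\noindent(b) Let $g$ be a cheapest circulation with $g_{ts}=k$, with $g^-(v^2)\ge1+\eta$ on $A$, and with $g^-(v^2)\ge1$ on $W-A$. This is a network flow problem whose bounds are multiples of $\eta$, so we may take $g/\eta$ integral. Since $f$ is feasible, $d(F)+\eta\,\pi(L)\le c(g)\le\Lambda$. The cut bounds follow from \eqref{eq:proj}.

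\smallskip\noindent(a) Let $f^*$ be a cheapest circulation $h$ subject to
\[ h^-(s)=k,\qquad h^-(v^2)\ge1\ \ (v\in W-A),\qquad h^-(B)\ge1\ \ (\emptyset\ne B\subseteq A). \]
Use the ellipsoid method to find $f^*$ and an optimal dual solution. The dual has potentials $\phi$ and, for the three kinds of constraints, variables $p_s\in\mathbb R$, $p_{v^2}\ge0$ and $y_B\ge0$. Put $p_b=0$ at all other nodes $b$, and let $\Pi=kp_s+\sum_vp_{v^2}$ and $\sigma=\sum_By_B$. Dual feasibility says that
\[ c'_{ab}:=c_{ab}+\phi_a-\phi_b-p_b\ \ge\sum_{B:\ a\notin B,\ b\in B}y_B\ \ge\ 0 \]
for every arc $ab$. Every circulation $h$ has $c(h)=c'(h)+\sum_bp_bh^-(b)$. By complementary slackness, $c'(f^*)=\sigma$ and $c(f^*)=\sigma+\Pi$.

All arcs of $D$ at nodes of $A$ are outer arcs, so $f^-(B)\ge1+\eta$ for nonempty $B\subseteq A$. Hence
\[ \Lambda\ge c(f)\ge(1+\eta)\sigma+\Pi=c(f^*)+\eta\sigma . \]
Now declare all nodes of $D$ outside $A$ to be depots. Every circulation with inflow at least $1$ on all nonempty subsets of $A$ has $c'$-cost at least $\sigma$. So $f^*$ is optimal for $c'$ in the sense of Theorem~\ref{thm:ct}. Let $g$ be the integral circulation that theorem provides.

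Then $g_{ts}=k$ and $g^-(v^2)\ge1$. If $p_{v^2}>0$, the inflow of $f^*$ at $v^2$ is exactly $1$, and so is that of $g$. Therefore
\[ d(F)+\pi(L)\le c(g)=c'(g)+\Pi\le15\sigma+\Pi=c(f^*)+14\sigma\le14\Lambda/\eta . \]
The cut bounds follow from \eqref{eq:proj} and from $F^-(B)=g^-(B)\geq 1$ for nonempty $B\subseteq A$.
\end{proof}

\subsection{Bounding the Integrality Gap}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:paths}, each call in the first loop has $\Lambda=O(\OLP)+2d(Z)$. The iteration then increases $d(Z)$ by at most $14\Lambda/\eta$. Since $\eta$ and $M$ are absolute constants, $d(Z)$, $\sum_id(H_i)$ and $\sum_i\pi(L_i)$ are all $O(\OLP)$. Each call in the second loop therefore has $\Lambda=O(\OLP)$. So $d(Y)$ and $\sum_i\pi(L_i')$ are $O(\OLP)$ too.

Every positive value of $Y$ is at least $\frac{\eta}{3M}$. Thus the arcs in its support have total cost at most $\frac{3M}{\eta}d(Y)$. By Lemmas~\ref{lem:sparse} and~\ref{lem:conn}, the algorithm returns exactly $k$ paths of cost $O(\OLP)$ that visit all of $R$. By Lemma~\ref{lem:inv}, any other node was deleted in the preprocessing or lies in some $L_i$ or $L_i'$. So the penalty is $O(\OLP)$ as well. The algorithm makes a constant number of calls to deterministic polynomial-time subroutines.
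\end{proof}

\subsection{Varying the Endpoints}

The reductions of \cite{Fr} for other ways of specifying endpoints also work with penalties. For free start nodes, add a source at distance $0$ to every node. For prescribed start nodes $s_1,\dots,s_k$, add a source $s$ and paths $s,s_i',s_i$ of cost $0$, and give the new nodes $s_i'$ very large penalties. In both cases make the other new arcs very expensive and take the metric closure. As we return exactly $k$ paths, each $s_i$ starts exactly one of them. End nodes are treated symmetrically. So Theorem~\ref{thm:main} covers all these variants, provided the pairing of start nodes with end nodes is not prescribed.

\section{Rounding Arbitrary Flows}\label{sec:flows}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Put $z_v=\max\{0,1-\lambda_x(v)\}$, so that $(x,z)$ is feasible for LP~\eqref{lp}. Associate with each collection of $k$ paths the vector formed by its cost and the indicator of its missed nodes. Suppose no convex combination of these finitely many vectors is at most $C\cdot(d(x),z)$. By separation there are rational $\alpha\ge0$ and $\pi\ge0$ such that every collection has
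\[ \alpha\cdot\text{cost}+\pi(\text{missed nodes})>C\Big(\alpha\, d(x)+\sum_v\pi_vz_v\Big). \]
This contradicts Theorem~\ref{thm:main} for the metric $\alpha d$.
\end{proof}

\begin{corollary}
Let $m\geq 1$, and let $OPT_m$ be the least cost of $k$ paths from $s$ to $t$ that miss at most $m$ nodes. We can efficiently find $k$ paths of cost at most $2C\cdot OPT_m$ that miss at most $2Cm$ nodes.
\end{corollary}
\begin{proof}
Let $\ell\le OPT_m$ be the minimum of $d(x)$ under the constraints of LP~\eqref{lp} and $\sum_vz_v\le m$. Apply Theorem~\ref{thm:main} with all penalties equal to $\ell/m$. If $\ell=0$, use instead a common penalty $\pi>0$ for which $C\pi m$ is below every positive distance.
\end{proof}

For Theorem~\ref{thm:kappa} we need to compare two LP values. The proof, in Appendix~\ref{app:kappa}, uses the dual normalization introduced in \cite{KTV} for one path and extended in \cite{CT} to $k$ paths.

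\begin{lemma}\label{lem:kappa}
For $k\le\kappa<k+1$ we have $LP(\kappa)\ge(k+1-\kappa)\,LP(k)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
Apply Theorem~\ref{thm:main} with every penalty larger than $C\cdot LP(k)$. Since $\OLP\le LP(k)$, no node is missed. Lemma~\ref{lem:kappa} then gives the stated bound.

For tightness, let $|N|=k+1$. Arcs leaving $s$ or entering $t$ cost $0$ and all other arcs cost $1$. Any $k$ paths that visit all of $N$ cost at least $1$. Now send $\frac{\kappa}{k+1}$ units along each path $s,v,t$, and $1-\frac{\kappa}{k+1}$ units around a cycle through $N$. Each node receives one unit, and each larger set receives at least $\frac{2\kappa}{k+1}\ge1$ units from $s$. So $LP(\kappa)\le k+1-\kappa$.
\end{proof}

\section{Future Directions}\label{sec:future}

The ideal form of Theorem~\ref{thm:flow} would visit each node with probability at least $\min\{1,\lambda_x(v)\}$, still with $k$ paths and cost $O(d(x))$. Equivalently, Theorem~\ref{thm:main} would lose nothing on the penalties. For acyclic $x$ this follows from the integrality of network flows. We could neither prove nor refute it in general. The main obstacle is Lemma~\ref{lem:paths}: once nodes of small connectivity are kept, a narrow set need not have a cheap Hamiltonian path.

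The true integrality gap also remains open. Our bound is exponential in $M$, while we know of no instance with a gap above $2$. Is the gap for $k$ salesmen, with or without penalties, the same as for one?

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:sparse}}\label{app:sparse}

Rerouting one unit of the flow that enters a set, and paying for a diameter with a long path, are ideas from \cite{Sv,STV}. We use them to build an ordering of the nodes.

We maintain a list of processed nodes, initially $(s)$, the set $T$ of unprocessed nodes of $N$, and a $k$-flow $Y'$, initially $Y$. The invariant is that $Y'$ and $Y$ agree on arcs inside $T$, and that each node of $T$ receives the same total flow from outside $T$ in both.

While $T\ne\emptyset$, let $S$ be a strong component of the support of $Y[T]$ that no arc of $Y[T]$ enters. There are two cases.
\begin{itemize}
\item If $S\cap R=\emptyset$, append $S$ to the list in any order and call $S$ \emph{idle}.
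\item Otherwise $Y'$ sends at least one unit into $S$, all of it from processed nodes. Choose $a,b\in S$ maximizing $d_{ab}$, where $d_{aa}=0$. Let $P$ be a simple $a$-$b$ path in the support of $Y[S]$. Select exactly one unit of the flow entering $S$. Move the selected flow on each arc $uv$ to the walk that goes from $u$ to $a$, follows $P$, and goes from $b$ to $v$ (omitting the last step if $b=v$). Append the nodes of $P$ to the list in their order on $P$.
\end{itemize}
In the second case, each $v\in S$ off $P$ gets back from $b$ what it lost, so the invariant is preserved. The cost per rerouted unit grows by
\[ d_{ua}+d(P)+d_{bv}-d_{uv}\le d_{va}+d(P)+d_{bv}\le d(P)+2d_{ab}\le3d(P). \]
The paths $P$ are node-disjoint and use only arcs of $E$. So at the end $d(Y')\le d(Y)+3\sum_{uv\in E}d_{uv}$.

The flow on arcs into a node does not change after that node is processed. Hence, at the end, each node on one of the paths $P$ receives at least one unit from earlier nodes. Also, all flow entering an idle set comes from nodes that precede the whole set.

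Find a cheapest $k$-flow $F$ in the support of $Y'$ in which each node $v$ on one of the paths $P$ receives at least one unit from earlier nodes. This is a network flow problem: let the arcs from earlier nodes end at an auxiliary node, joined to $v$ by an arc with lower bound $1$. So we may take $F$ integral, and $d(F)\le d(Y')$.

Let $K\subseteq N$ be a component of $F$ other than that of $s$. Its earliest node is on no path $P$, so it lies in an idle set $S$. No arc of $F$ enters $K\cap S$, since its tail would be a still earlier node of $K$. By conservation no arc leaves $K\cap S$ either, so $K\subseteq S$ and $K\cap R=\emptyset$. Thus $R$ lies in the component of $s$, and extracting paths from $F$ finishes the proof.\qed

\subsection{Proof of Lemma \ref{lem:lift}}\label{app:lift}

Set $f=X$ on the outer arcs and $f_{ts}=k$. It remains to route flow among the copies of each path separately. Let $S$ be the node set of a path of $\cP$. The outer arcs create a supply $a_v=X(V-S,v)$ at $v^1$ and a demand $b_v=X(v,V-S)$ at $v^3$, with $a(S)=b(S)$.

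Split $v^2$ into an arc $v^-v^+$ with lower bound $r_v$. Give both $u^1v^1$ and $u^3v^3$ capacity $X_{uv}$, and give $u^+v^-$ capacity $2$ for each arc $uv$ of the path. The arcs $v^1v^-$, $v^-v^+$ and $v^+v^3$ have infinite capacity. Any routing within these bounds has the claimed cost. By Hoffman's theorem \cite{Schrijver}, one exists if, for every set $U$ of copies, the net supply of $U$ plus the lower bounds entering $U$ is at most the capacity leaving $U$.

Let $U_1,U_-,U_+,U_3\subseteq S$ be the sets of nodes whose respective copies lie in $U$. We may assume that no infinite arc leaves $U$, so $U_1\subseteq U_-\subseteq U_+\subseteq U_3$. Put $J=U_+-U_-$ and $B=U_3-U_1$, and note that $J\subseteq B$. Let $m$ count the arcs $uv$ of the path with $u\in U_+$ and $v\notin U_-$. We must show that
\[ a(U_1)-b(U_3)+r(J)\le X(U_1,S-U_1)+X(U_3,S-U_3)+2m . \]
Conservation of $X$ on $U_3$ gives $b(U_3)+X(U_3,S-U_3)=a(U_3)+X(S-U_3,U_3)$. So the inequality is equivalent to
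\[ r(J)\le\big[a(B)+X(U_1,S-U_1)+X(S-U_3,U_3)\big]+2m . \]
This is clear if $J=\emptyset$. Otherwise, the bracket is at least $X^-(B)$, which is at least $r_v$ for the first node $v$ of $J$.

For consecutive nodes $u,v$ of $J$, consider the first node after $u$ on the path that is not in $U_-$. It comes no later than $v$, and its predecessor is in $U_+$. Hence $m\ge|J|-1$. Since $r\le2$, the term $2m$ covers all remaining nodes of $J$.\qed

\subsection{Proof of Lemma \ref{lem:kappa}}\label{app:kappa}

The dual of the LP defining $LP(\kappa)$ has potentials $\phi$ and variables $y_B\ge0$ for nonempty $B\subseteq N$, subject to
\[ \sum_{B:\ u\notin B,\ v\in B}y_B\le d_{uv}+\phi_u-\phi_v\qquad(u\ne t,\ v\ne s). \]
Its objective is $\sigma-\kappa\Delta$, where $\sigma=\sum_By_B$ and $\Delta=\phi_s-\phi_t$. Among the optimal solutions for $\kappa=k$, take one that minimizes $\max\{\Delta,0\}$. Weak duality gives $LP(\kappa)\ge LP(k)-(\kappa-k)\Delta$. So it suffices to prove $\Delta\le LP(k)$, and we may assume $\Delta>0$.

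For fixed $\phi$, the vector $y$ is a maximum packing of $s$-rooted cuts. By Fulkerson's algorithm \cite{Fulkerson}, we may assume that its support $\mathcal L$ is laminar and that each member of $\mathcal L$ is strongly connected by tight arcs. Contract the maximal members of $\mathcal L$ in the graph of tight arcs.

Suppose some set of at most $k$ contracted nodes meets every $s$-$t$ path in this graph. Let $S$ consist of the original nodes that can be reached from $s$ along tight arcs while avoiding these members of $\mathcal L$. For small $\epsilon>0$, lower $\phi$ by $\epsilon$ on $S$, and lower $y$ by $\epsilon$ on these members. Every tight arc leaving $S$ enters one of them, so the solution stays feasible. The objective for $k$ does not decrease and $\Delta$ does, a contradiction.

By Menger's theorem, there are therefore $k+1$ tight $s$-$t$ paths, not necessarily distinct, no two of which share a contracted node. Any two nodes of a member of $\mathcal L$ are joined inside it by a tight path that enters each smaller member at most once. To find one, contract the children, take a simple path, and recurse. So we can expand the $k+1$ paths in such a way that, taken together, they enter each member of $\mathcal L$ at most once.

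Along a tight $s$-$t$ path $P$, the variables of the sets entered sum to $d(P)+\Delta\ge\Delta$. Hence $\sigma\ge(k+1)\Delta$, and $LP(k)=\sigma-k\Delta\ge\Delta$.\qed

\end{document}
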